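# Magnetic NLS solitons beyond the Ehrenfest time

Claude

*Autonomous unpublished manuscript*

**Abstract.** Squassina proved that a soliton of the semiclassical magnetic nonlinear Schrödinger equation follows the Lorentz law with error $O(\varepsilon)$ on bounded time intervals, provided the magnetic potential is small. We remove the smallness assumption and pass the logarithmic (Ehrenfest) time scale. For smooth fields, in every dimension and for every mass-subcritical power, suitably prepared solitons persist with error $O(\varepsilon^2)$ up to time $\varepsilon^{-k}$, for every $k$. For $p>1/2$, the gauge-covariant ground state itself persists up to time $c/\varepsilon$. No hypothesis on internal modes or resonances is needed.

## 1. Introduction

Let $N\ge1$, $0<p<2/N$ and $f(u)=|u|^{2p}u$. We study
$$i\varepsilon\partial_t\phi=H\phi-f(\phi),\qquad H=\tfrac12(-i\varepsilon\nabla-A)^2+V. \tag{1.1}$$
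Let $r$ be the positive radial $H^1$ solution of $-\frac12\Delta r+r=r^{2p+1}$, and let $m=\int r^2$. For $z=(q,\xi)\in\mathbb R^{2N}$ put
$$B_{jk}=\partial_jA_k-\partial_kA_j,\qquad F(z)=-\nabla V(q)+B(q)\xi,\qquad E_{cl}(z)=\tfrac12|\xi|^2+V(q).$$
The Lorentz law is
$$\dot q=\xi,\qquad \dot\xi=F(q,\xi).\tag{1.2}$$
For $N=3$ we have $B\xi=\xi\times\operatorname{curl}A$. The opposite sign printed in [1] comes from a transposed matrix.

### Previous results

Squassina [1], improving on Selvitella [2], considered $V,A\in C^3_b$ and the datum $\phi(0)=\phi^S_{z_0}$, where
$$\phi^S_z(x)=r\Big(\frac{x-q}\varepsilon\Big)e^{\frac i\varepsilon[A(q)\cdot(x-q)+\xi\cdot x]}.$$
If $\|A\|_{C^2}$ is small, he proved that $\phi(t)=e^{i\gamma(t)}\phi^S_{z(t)}+O(\varepsilon)$ in scaled $H^1$ on bounded time intervals, with $z(t)$ solving (1.2). Without smallness his theorem describes only $|\phi|$.

More is known when $A=0$. All times below are in the scaling of (1.1).

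- Bronski–Jerrard [3] and Keraani [4] treat bounded times, as does the recent cubic–quintic result of Ardila–Carles [5].
- Fröhlich–Gustafson–Jonsson–Sigal [6] yields error $\varepsilon^{1-\theta}$ for $t\le c\theta\log(1/\varepsilon)$. For $N=p=1$, Holmer–Zworski [7] obtain error $\varepsilon^{2-\theta}$ on this time scale; see also [8].
- Jonsson–Fröhlich–Gustafson–Sigal [9] reach $t\sim\varepsilon^{-1/2}$ for energies within $O(\varepsilon)$ of the bottom of a confining well. Gang–Sigal [10] prove relaxation near the bottom of a well under spectral hypotheses.

Longer times are known in other regimes. Bambusi–Maspero [11] reach all polynomial times for slow solitons in a small potential on $\mathbb R^3$, assuming there are no internal modes or threshold resonances. Benci–Ghimenti–Micheletti [12] use a scaling in which the binding energy dominates the potential.

For general potentials and energies of order one in (1.1), I know of no result beyond logarithmic times, even when $A=0$.

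### Setting

For $k=3$ or $k=\infty$, hypothesis $(\mathrm H_k)$ means the following:

- $V,A\in C^k$ and $V\ge0$;
- the derivatives of $V$ of orders $2,\dots,k$ and of $B$ of orders $0,\dots,k-1$ are bounded;
- the derivatives of $A$ of order at most $3$ grow at most polynomially.

Harmonic traps and constant magnetic fields of any strength are allowed. The potentials of [1] satisfy $(\mathrm H_3)$.

A *solution* is a function $\phi\in C([0,\infty);D(H))\cap C^1([0,\infty);L^2)$ satisfying (1.1). As in [1], where it is the admissibility hypothesis, we take existence as given and prove a priori estimates. For the Cauchy problem see [13, 14].

Functions of $x$ are integrated against $\varepsilon^{-N}dx$, and functions of $y=(x-q)/\varepsilon$ against $dy$. We write $\|\cdot\|$ for the $L^2$ norm, $\langle u,v\rangle=\operatorname{Re}\int u\bar v$, and
$$\|\psi\|_X^2=\|(-i\varepsilon\nabla-A)\psi\|^2+\|\sqrt{1+V}\,\psi\|^2 .$$
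For bounded $A,V$ this norm is equivalent to that of [1]. Solutions conserve the mass and the energy $E(\phi)=\langle H\phi,\phi\rangle-\frac1{p+1}\int|\phi|^{2p+2}$. We use the unitary, gauge-covariant frame
$$(G_{\gamma,z}v)(x)=\exp\Big(i\gamma+i\xi\cdot y+i\int_0^1A(q+\theta\varepsilon y)\cdot y\,d\theta\Big)\,v(y).$$

### New results

**Theorem 1.** *Assume $(\mathrm H_\infty)$. Fix an integer $n\ge2$, a number $E_*>0$, and $\alpha\in(0,1]$ with $\alpha<2p$. Put $\Omega=\{E_{cl}<E_*+1\}$. There are constants $c,C,\varepsilon_0>0$ and profiles $U_z$, with $U_z=r+O(\varepsilon^2)$ in the Schwartz space $\mathcal S$ uniformly in $z\in\Omega$, such that the following holds.*

*Let $\varepsilon\le\varepsilon_0$, $\varepsilon^n\le\delta\le\varepsilon$ and $E_{cl}(z_0)\le E_*$. Let $\phi$ be a solution with $\|\phi(0)-G_{\gamma_0,z_0}U_{z_0}\|_X\le\delta$. Then there is a $C^1$ path $(\gamma,z)(t)$ starting at $(\gamma_0,z_0)$ such that, for*
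$$0\le t\le T:=c\min\{\varepsilon\delta^{-\alpha},\ \delta^{-\alpha/2}\},$$
*we have*
$$\|\phi(t)-G_{\gamma,z}U_z\|\le C\delta,\qquad \|\phi(t)-G_{\gamma,z}U_z\|_X\le C\delta(1+t),\tag{1.3}$$
$$|\dot q-\xi|+|\dot\xi-F(z)|+|E_{cl}(z)-E_{cl}(z_0)|\le C(\varepsilon^2+\delta).\tag{1.4}$$

**Corollary 2.** *Assume $(\mathrm H_\infty)$ and let $\varepsilon$ be small.*

*(a) Let $k\ge2$ and let $n$ be large enough. If $\|\phi(0)-G_{\gamma_0,z_0}U_{z_0}\|_X\le\varepsilon^n$, then for $0\le t\le\varepsilon^{-k}$,*
$$\|\phi(t)-G_{\gamma,z}r\|_X\le C\varepsilon^2,\qquad\|\phi(t)-G_{\gamma,z}U_z\|_X\le C\varepsilon^k .$$

*(b) Let $\phi(0)=G_{\gamma_0,z_0}r$. Alternatively, let $\phi(0)=\phi^S_{z_0}$ with the Jacobian $\nabla A(q_0)$ antisymmetric, as for $A=0$ or a constant field in the symmetric gauge. If $p>1/2$, then for $0\le t\le c/\varepsilon$,*
$$\|\phi(t)-G_{\gamma,z}r\|\le C\varepsilon^2,\qquad\|\phi(t)-G_{\gamma,z}r\|_X\le C\varepsilon^2(1+t).$$
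*If $1/4<p\le1/2$, the same holds for $t\le\varepsilon^{-\theta}$, for any fixed $\theta<4p-1$.*

*In both cases the left side of (1.4) is $O(\varepsilon^2)$.*

**Theorem 3.** *Assume $(\mathrm H_3)$. Let $\phi(0)=\phi^S_{z_0}$ and let $z(t)$ solve (1.2) with $z(0)=z_0$. There are $C$ and phases $\gamma(t)$ such that*
$$\|\phi(t)-G_{\gamma(t),z(t)}r\|_X\le C\varepsilon e^{Ct}\qquad(t\ge0,\ 0<\varepsilon\le1).$$
*If $\nabla A$ is bounded, $G_{\gamma,z}r$ may be replaced by $e^{i\tilde\gamma}\phi^S_z$ for a suitable phase $\tilde\gamma(t)$.*

Theorem 3 removes the smallness assumption from [1], for the same data and the same regularity. Theorem 1 is the main result. Its path solves the Lorentz law up to the error (1.4); we do not claim that it stays near a single exact orbit for such long times.

**Method.** The usual Lyapunov functional is the energy of the perturbation in the frame of the soliton. The external force changes it at a rate proportional to itself, which limits the argument to logarithmic times. We use instead the *number* of excitations, that is, the symplectic norm of the positive-frequency part of the perturbation. Modulo the soliton directions, this number is equivalent to the squared $L^2$ norm. Adapting Nenciu's superadiabatic projections [15], we correct it so that the linearized flow conserves it to any order in $\varepsilon$. A Morawetz estimate controls the nonlinear terms.

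## 2. Preliminaries

### 2.1. The ground state

Put $\Lambda r=\frac1pr+y\cdot\nabla r$ and $\mathcal E(u)=\frac12\|\nabla u\|^2-\frac1{p+1}\int|u|^{2p+2}$. Let $L=-\frac12\Delta+1-f'(r)$, where $f'$ is the real-linear differential. Direct computation gives
$$L(ir)=L\partial_jr=0,\quad L(iy_jr)=-i\partial_jr,\quad L\Lambda r=-2r,\quad\langle\Lambda r,r\rangle=(\tfrac1p-\tfrac N2)m>0.\tag{2.1}$$
We use the following classical facts [13, 16, 17, 18].

- **(G1)** $r\asymp\langle y\rangle^{-(N-1)/2}e^{-\sqrt2|y|}$, and $|\partial^\mu r|\le C_\mu r$ for all $\mu$.
- **(G2)** $\ker L=\operatorname{span}_{\mathbb R}\{ir,\partial_jr\}$. If $w\in H^1$ is orthogonal to $r,\ i\Lambda r,\ y_jr,\ i\partial_jr$ for all $j$, then $\langle Lw,w\rangle\ge c_1\|w\|_{H^1}^2$, with a fixed $c_1\in(0,1)$.
- **(G3)** $r$ minimizes $\mathcal E$ on $\{\|u\|^2=m\}$. On this set, if $\mathcal E(u)-\mathcal E(r)$ is small enough, then $\inf_{\gamma,b}\|u-e^{i\gamma}r(\cdot-b)\|_{H^1}^2\le C(\mathcal E(u)-\mathcal E(r))$.

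Since $V\ge0$ has bounded Hessian, $|\nabla V|^2\le CV$. Hence $\xi$, $V(q)$, $\nabla V(q)$ and $F$ are bounded on $\Omega$.

### 2.2. The moving frame

Write $G=G_{\gamma,z}$ and $x=q+\varepsilon y$. Define
$$\mathsf a=\varepsilon\int_0^1\theta B(q+\theta\varepsilon y)y\,d\theta,\qquad \mathsf b=\varepsilon\int_0^1B(q+\theta\varepsilon y)y\,d\theta,\qquad D=-i\nabla_y+\mathsf a,$$
$$W=V(x)-V(q)+\varepsilon F(z)\cdot y+\xi\cdot\mathsf b,\qquad h=\tfrac12D^2+1+W.$$
By antisymmetry of $B$, we have $W=O(\varepsilon^2|y|^2)$.

The line integral of $A$ from $q$ to $x$ has $x$-gradient $A(x)+\mathsf a$ and $q$-gradient $-A(q)+\mathsf b-\mathsf a$, as one sees by integrating by parts in $\theta$. In particular $(-i\varepsilon\nabla-A)G=G(\xi+D)$.

On the space of parameters $(\gamma,q,\xi)$ introduce the vector fields
$$Z=(Z^0,Z',Z'')=\big(\partial_\gamma,\ -\varepsilon\nabla_q-(\xi+A(q))\partial_\gamma,\ \nabla_\xi\big),$$
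$$Z_*=\varepsilon\xi\cdot\nabla_q+\varepsilon F\cdot\nabla_\xi+\big(1+\tfrac12|\xi|^2+\xi\cdot A(q)-V(q)\big)\partial_\gamma .$$
Let $S=(1,\ D-\mathsf b,\ y)$, a list of $2N+1$ symmetric operators. The indices $a,b$ run over these components. For $v=v(z,y)$, the gradient formulas give
$$Z_a(Gv)=G(Z_a+iS_a)v,\qquad (H-iZ_*)(Gv)=G(h-iZ_*)v.\tag{2.2}$$
The field $Z^0$ commutes with all the others, as do the $Z_j''$ among themselves, and
$$\begin{aligned}&[Z_j',Z_*]=-\varepsilon^2\partial_{q_j}F\cdot Z'',&&[Z_j'',Z_*]=-Z_j'+\varepsilon\partial_{\xi_j}F\cdot Z'',\\&[Z_j',Z_k']=\varepsilon B_{jk}(q)Z^0,&&[Z_j',Z_k'']=\delta_{jk}Z^0.\end{aligned}\tag{2.3}$$
Along a $C^1$ path, define $\sigma=(\sigma^0,\sigma',\sigma'')$ by $\varepsilon\frac d{dt}=Z_*+\sigma\cdot Z$. Thus
$$\sigma'=\xi-\dot q,\qquad\sigma''=\varepsilon(\dot\xi-F(z)).\tag{2.4}$$

### 2.3. Balance laws

Suppose $\psi=Gv\in C(D(H))\cap C^1(L^2)$ solves $(i\varepsilon\partial_t-H)\psi=Ge$ along such a path. Put $\rho=|v|^2$ and $\mathsf j=\operatorname{Re}(\bar vDv)$. In the moving frame the usual local mass and momentum laws read, with summation over repeated indices,
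$$\varepsilon\partial_t\rho+\operatorname{div}(\mathsf j+\sigma'\rho)=2\operatorname{Im}(\bar ve),\tag{2.5}$$
$$\begin{aligned}&\varepsilon\partial_t\mathsf j_k+\partial_l\big(\operatorname{Re}(\overline{D_kv}D_lv)+\sigma_l'\mathsf j_k\big)-\tfrac14\partial_k\Delta\rho\\&\qquad=\varepsilon\big[(F(x,\xi)-\dot\xi)\rho+B(x)\mathsf j\big]_k+2\operatorname{Im}(e\overline{D_kv})-\partial_k\operatorname{Re}(\bar ve).\end{aligned}\tag{2.6}$$
They hold in distributions because $\psi\in C(H^2_{loc})\cap C^1(L^2)$. All the densities and fluxes are integrable, so we may test with $C_b^\infty$ functions. The forcing $e=-f(v)$ contributes $0$ to (2.5) and $\frac p{p+1}\partial_k\rho^{p+1}$ to (2.6).

## 3. Proof of Theorem 3

We use a gauge-covariant form of the modulated energy of [3, 4]. Write $\phi=G_{0,z(t)}u$, so that $\sigma'=\sigma''=0$, and let $\rho,\mathsf j$ be the densities of $u$. Put
$$\mathcal K=\tfrac12\|Du\|^2-\tfrac1{p+1}\int\rho^{p+1}=E(\phi)-\int V(x)\rho-\xi\cdot\int\mathsf j-\tfrac m2|\xi|^2 .$$
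Since $|Du|^2=|\nabla|u||^2+|\mathsf j|^2/\rho$,
$$\eta:=\mathcal K-\mathcal E(r)+\frac{\varepsilon^2}2\int|y|^2\rho=\big[\mathcal E(|u|)-\mathcal E(r)\big]+\frac12\int\frac{|\mathsf j|^2}\rho+\frac{\varepsilon^2}2\int|y|^2\rho .$$
All three terms on the right are nonnegative. The second moment is finite, by (2.5) with a truncated weight. From (2.5) and (2.6),
$$\dot\eta=\int\big(F(x,\xi)-F(q,\xi)+\varepsilon y\big)\cdot\mathsf j\le C\varepsilon\int|y||\mathsf j|\le C\eta .$$
At $t=0$ we have $\rho=r^2$ and $\mathsf j=(A(q_0)-A(q_0+\varepsilon y))r^2$. Hence $\eta(t)\le C\varepsilon^2e^{Ct}$.

Next put $Y=\varepsilon\int y\rho$ and $\Xi=\int\mathsf j$. The balance laws and Taylor's formula give
$$\dot Y=\Xi,\qquad\dot\Xi=\partial_qF(z)Y+B(q)\Xi+O(\eta).$$
As $r$ is even, $Y(0)=0$ and $\Xi(0)=O(\varepsilon^2)$. Therefore $|Y|\le C\varepsilon^2e^{Ct}$.

Conservation of energy, with the diamagnetic and Gagliardo–Nirenberg inequalities, gives $\|\phi\|_X\le C$. So we may assume that $\varepsilon e^{Ct}$ is small. Since $|\mathsf a|\le C\varepsilon|y|$,
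$$\mathcal E(u)-\mathcal E(r)=\mathcal E(|u|)-\mathcal E(r)+\frac12\int\frac{|\mathsf j-\mathsf a\rho|^2}\rho\le C\eta .$$
By (G3), $\|u-e^{i\gamma}r_b\|_{H^1}\le C\varepsilon e^{Ct}$ for some $\gamma$ and some $r_b=r(\cdot-b)$. Moreover
$$|mb-Y/\varepsilon|\le\big\||u|-r_b\big\|\,\big(\|yu\|+\|yr_b\|\big)\le C\varepsilon e^{Ct}(1+|b|).$$
Thus $|b|\le C\varepsilon e^{Ct}$. Consequently $v=u-e^{i\gamma}r$ satisfies $\|v\|_{H^1}+\varepsilon\|yv\|\le C\varepsilon e^{Ct}$, and this controls $\|Gv\|_X$.

The last assertion follows from
$$\phi^S_z=G_{\xi\cdot q/\varepsilon,\,z}(e^{-i\vartheta}r),\qquad\vartheta=\int_0^1\big(A(q+\theta\varepsilon y)-A(q)\big)\cdot y\,d\theta,\tag{3.1}$$
because $|\vartheta|+|\nabla\vartheta|\le C\varepsilon\langle y\rangle^2$ when $\nabla A$ is bounded. ∎

## 4. The corrected soliton

From now on assume $(\mathrm H_\infty)$. In Sections 4 and 5, expansions in powers of $\varepsilon$ and $O(\cdot)$ bounds are uniform in $z\in\Omega$ and hold for every $z$-derivative. The coefficients of $h$ and $S$ have Taylor expansions in $\varepsilon$ whose terms are polynomials in $y$. The remainders and their derivatives are bounded by the corresponding power of $\varepsilon$ times a polynomial in $|y|$.

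**Lemma 4.** *There are $U=U_z(y)$ and a real vector $s=(s^0,0,s'')$, polynomial in $\varepsilon$ with coefficients in $C_b^\infty(\Omega)$, with the following properties.*

1. *$U=r(1+\omega)$, where $|\omega|\le\frac12$, and $\omega$ and each of its derivatives is $O(\varepsilon^2\langle y\rangle^l)$ for some $l$.*
2. *$s^0=O(\varepsilon^2)$ and $s''=O(\varepsilon^3)$.*
3. *$U$ and the coefficients of $f'(U)$ have expansions in $\mathcal S$.*
4. *$\|U\|^2=m+O(\varepsilon^{2n})$ and, with $\mathsf Z=Z_*+s\cdot Z$,*
$$\mathrm{Res}:=(h+s\cdot S-i\mathsf Z)U-f(U)=O(\varepsilon^{2n})\quad\text{in }\mathcal S.$$

*Proof.* Since $f$ is not smooth at $0$, we work, as in [19], in the class $\mathcal Y$ of functions each of whose derivatives is $O(\langle y\rangle^lr)$ for some $l$.

We first show that if $g\in\mathcal Y$ is orthogonal to $\ker L$, then the solution $v\perp\ker L$ of $Lv=g$ lies in $\mathcal Y$. By ellipticity $v\in H^\infty$. Also $v=\Gamma*(g+f'(r)v)$, where the kernel $\Gamma$ of $(1-\frac12\Delta)^{-1}$ is integrable and is $O(e^{-\sqrt2|y|})$ at infinity. Convolution with $\Gamma$ preserves the bound $O(e^{-\lambda|y|})$ for $0\le\lambda<\sqrt2$. It sends $O(\langle y\rangle^le^{-\sqrt2|y|})$ to $O(\langle y\rangle^{l+N}e^{-\sqrt2|y|})$ for $l\ge0$. Each iteration gains a factor $r^{2p}$, so finitely many iterations and (G1) give the bound on $v$. Derivatives follow by differentiating the equation and using induction.

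We now construct formal series $U=r+\sum_{k\ge1}\varepsilon^kU_k$ and $s=\sum_{k\ge1}\varepsilon^ks_k$, with $U_k\in\mathcal Y$. We expand $f(U)=r^{2p+1}f(U/r)$ by Taylor's formula at $U/r=1$; its coefficients then lie in $\mathcal Y$.

Suppose the terms of order less than $k$ give $\mathrm{Res}=\varepsilon^kg_k+O(\varepsilon^{k+1})$ and $\|U\|^2=m+O(\varepsilon^k)$. We must solve
$$LU_k+s_k^0r+s_k''\cdot yr=-g_k .$$
Since $\mathsf Z$ is $O(\varepsilon)$ on functions of $z$,
$$\langle\mathrm{Res},iU\rangle=-\tfrac12\mathsf Z\|U\|^2=O(\varepsilon^{k+1}).$$
Hence $g_k\perp ir$. Choose $s_k''$ so that $g_k+s_k''\cdot yr\perp\partial_jr$ for all $j$. The equation is then solvable in $\mathcal Y$ with $s_k^0=0$. By (2.1) we may add a real multiple of $(\Lambda r,2)$ to $(U_k,s_k^0)$, and we use this to obtain $\|U\|^2=m+O(\varepsilon^{k+1})$.

The term of order $\varepsilon$ in $h$ is $-\frac i2B(q)y\cdot\nabla$, which annihilates the radial function $r$. So $U_1=0$ and $s_1=0$. Then $\operatorname{Re}g_2$ is a quadratic form in $y$ times $r$. It is even, so $s_2''=0$.

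Finally take $\omega=\chi(\varepsilon^{\kappa_0} y)\sum_{k=2}^{2n-1}\varepsilon^kU_k/r$, where $\chi\in C_c^\infty$ equals $1$ near $0$, and truncate $s$ at the same order. For small $\kappa_0>0$ and small $\varepsilon$ we have $|\omega|\le\frac12$, so Taylor's formula for $f(1+\omega)$ and $f'(1+\omega)$ holds with uniform remainders. Every error caused by the cutoff carries a positive power of $r$ and is supported in $|y|\gtrsim\varepsilon^{-\kappa_0}$. It is therefore $O(\varepsilon^\infty)$ in $\mathcal S$. ∎

Define the linearized operator and the tangent vectors by
$$\mathsf L=h+s\cdot S-f'(U),\qquad\tau=(Z+iS)U=(ir,\nabla r,iyr)+O(\varepsilon).$$
By (2.3), $[Z_a,\mathsf Z]=\sum_bc_{ab}Z_b$, where the real coefficients $c_{ab}(z)$ are polynomials in $\varepsilon$. At order zero the only nonzero commutators are $[Z_j'',\mathsf Z]=-Z_j'$.

By (2.2), $(H-i\mathsf Z)(GU)-f(GU)=G\,\mathrm{Res}$. Applying $Z_a$ and using (2.2) again gives
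$$(\mathsf Z+i\mathsf L)\tau_a+\sum_bc_{ab}\tau_b=O(\varepsilon^{2n})\quad\text{in }\mathcal S.\tag{4.1}$$

## 5. The number of excitations

We complexify. For a function $w$, write $\mathbf w=(w,\bar w)\in L^2(\mathbb R^N;\mathbb C^2)$. These are the fixed vectors of the conjugation $\mathsf C(u_1,u_2)=(\bar u_2,\bar u_1)$. Put
$$J=\operatorname{diag}(1,-1),\quad\Pi=\operatorname{diag}(1,0),\quad(u,v)_J=(Ju,v)_{L^2},\quad K^\dagger=JK^*J.$$
Let $\mathcal L$ be the complex-linear operator with $\mathcal L\mathbf w=(\mathsf Lw,\overline{\mathsf Lw})$, and set $\mathcal H=J\mathcal L$. Then $i\mathsf L$ corresponds to $i\mathcal H$, and $\mathcal H$ is symmetric for $(\cdot,\cdot)_J$. It has an expansion $\sum\varepsilon^k\mathcal H_k$, with
$$\mathcal H_0=J\mathcal L_0=J(1-\tfrac12\Delta)+\mathcal W ,$$
where $\mathcal W$ is a Schwartz matrix potential independent of $z$. Each $\mathcal H_k$ with $k\ge1$, and each remainder, is a *diagonal* first-order operator plus a Schwartz matrix potential. Its coefficients and their derivatives are polynomially bounded.

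Write $L^2_l=\langle y\rangle^{-l}L^2$ and $H^{\pm1}_l=\langle y\rangle^{-l}H^{\pm1}$. We use two classes of operators, with their natural seminorms.

- $\mathscr B$ consists of the operators bounded $L^2_{-l}\to L^2_l$ for all $l$.
- $\mathscr C$ consists of the operators $K$ bounded $L^2_{-l}\to H^1_l$ and $H^{-1}_{-l}\to L^2_l$ for all $l$, and such that $[\mathcal H_0,K]\in\mathscr B$.

Commutators are understood as forms on $\bigcap_lH^1_l$. The space $\mathscr A=\mathbb C1+\mathbb C\Pi+\mathscr C$ is an algebra stable under $\dagger$, and $\mathscr C$ is an ideal in it. Because $\Pi$ commutes with diagonal operators, each $[\mathcal H_k,\cdot]$ is a derivation $\mathscr A\to\mathscr B$.

Let $\nu=(i\Lambda r,\ yr,\ i\nabla r)$, again a list of $2N+1$ functions.

**Lemma 5.** *There is a projection $P_0=P_0^\dagger\in\Pi+\mathscr C$ commuting with $\mathcal H_0$, with the following properties.*

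1. *$\mathcal H_0$ is injective on $H^1\cap\operatorname{ran}P_0$.*
2. *For every $w\in L^2$,*
$$\|w\|^2\le C\Big((P_0\mathbf w,\mathbf w)_J+\langle w,r\rangle^2+\sum_a\langle w,\nu_a\rangle^2\Big).$$
3. *If $Y\in\mathscr B$ and $P_0Y+YP_0=Y$, there is $K\in\mathscr C$ with $[\mathcal H_0,K]=Y$ and $P_0K+KP_0=K$. It depends linearly and continuously on $Y$.*

*Proof.* **The gap.** Let $\mathcal V_0$ be the complex span of the vectors $\mathbf g$ with $g\in\{ir,\Lambda r,\partial_jr,iy_jr\}$. By (2.1), $\mathcal H_0\mathcal V_0\subset\mathcal V_0$, $\mathcal H_0^2\mathcal V_0=0$, and $(\cdot,\cdot)_J$ is nondegenerate on $\mathcal V_0$. Let $\mathcal V_1$ be its $J$-orthogonal complement. The splitting $L^2=\mathcal V_0\oplus\mathcal V_1$ is invariant under $\mathcal H_0$ and $\mathsf C$. By (G2),
$$(\mathcal L_0u,u)\ge c_1\|u\|_{H^1}^2\qquad\text{on }\mathfrak h:=\mathcal V_1\cap H^1 .$$

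For $|\operatorname{Re}\zeta|<1$, the operator $\mathcal H_0-\zeta:H^2\to L^2$ is Fredholm of index zero. If $\mathcal H_0u=\zeta u$ with $u\neq0$ and $\zeta\ne0$, then $u\in\mathcal V_1$ and $c_1\|u\|^2\le(\mathcal L_0u,u)=\zeta(u,u)_J$. Thus $\zeta$ is real and $|\zeta|\ge c_1$. So $0$ is the only spectral point in the strip $|\operatorname{Re}\zeta|<c_1$.

Give $\mathfrak h$ the inner product $(\mathcal L_0\cdot,\cdot)$. On the domain $\mathcal V_1\cap H^3$, the operator $\mathcal H_0$ is symmetric in $\mathfrak h$. It is self-adjoint, because $\mathcal H_0-\zeta$ is onto for nonzero $\zeta$ in the strip. It has no kernel in $\mathfrak h$, so its spectrum there avoids $(-c_1,c_1)$. Define $P_0=1_{(0,\infty)}(\mathcal H_0)$ on $\mathfrak h$ and $P_0=0$ on $\mathcal V_0$. This gives assertion 1.

**Localization.** For $\zeta=c_1/2+i\lambda$, let $\mathcal R$ and $\mathcal R_0$ be the resolvents of $\mathcal H_0$ and $J(1-\frac12\Delta)$ at $\zeta$. For every integer $l$, both satisfy
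$$\|\cdot\|_{L^2_l\to L^2_l}\le C\langle\lambda\rangle^{-1},\qquad\|\cdot\|_{L^2_l\to H^1_l}+\|\cdot\|_{H^{-1}_l\to L^2_l}\le C\langle\lambda\rangle^{-1/2}.\tag{5.1}$$
For $\mathcal R_0$ this follows by differentiating its Fourier symbol. The operator $\mathcal R$ is uniformly bounded on $L^2$, by a Neumann series for large $|\lambda|$. Then (5.1) follows from $\mathcal R=\mathcal R_0-\mathcal R_0\mathcal W\mathcal R_0+\mathcal R_0\mathcal W\mathcal R\mathcal W\mathcal R_0$.

The spectral theorem on $\mathfrak h$, and the formula $\mathcal R=-\zeta^{-1}-\zeta^{-2}\mathcal H_0$ on $\mathcal V_0$, give the strong limit
$$P_0=\frac12+\frac1{2\pi}\,\mathrm{p.v.}\!\int\mathcal R\,d\lambda=\Pi-\frac1{2\pi}\int\mathcal R_0\mathcal W\mathcal R\,d\lambda .\tag{5.2}$$
By (5.1) the last integral converges in the weighted norms defining $\mathscr C$. Also $[\mathcal H_0,P_0-\Pi]=-[\mathcal W,\Pi]\in\mathscr B$. Hence $P_0\in\Pi+\mathscr C$, and (5.2) extends to $L^2$. Since $\mathcal R(\zeta)^\dagger=\mathcal R(\bar\zeta)$, we have $P_0^\dagger=P_0$.

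**Assertion 2.** For $u\in H^1\cap\operatorname{ran}P_0$ we have $(u,u)_J=(\mathcal L_0\mathcal H_0^{-1}u,u)\ge0$. By density the form is nonnegative on $\operatorname{ran}P_0$. There the Cauchy–Schwarz inequality gives
$$\|u\|^2=(u,P_0Ju)_J\le(u,u)_J^{1/2}\,\|P_0\|\,\|u\| .$$
Thus $\|P_0\mathbf w\|^2\le C(P_0\mathbf w,\mathbf w)_J$. Since $\mathsf C$ anticommutes with $\mathcal H_0$, the $\mathcal V_1$-component of $\mathbf w$ is $P_0\mathbf w+\mathsf CP_0\mathbf w$. The $\mathcal V_0$-component is a linear function of $\langle w,r\rangle$ and the $\langle w,\nu_a\rangle$.

**Assertion 3.** Put $Y'=[Y,P_0]$ and $K=\frac1{2\pi}\int\mathcal RY'\mathcal R\,d\lambda$, which converges by (5.1). We have $[\mathcal H_0,\mathcal RY'\mathcal R]=[Y',\mathcal R]$, so (5.2) gives $[\mathcal H_0,K]=[Y',P_0]=Y$. Since $\mathcal R$ commutes with $P_0$, the operator $K$ is off-diagonal with respect to $P_0$, as $Y'$ is. ∎

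Define the derivation $\mathscr DK=\mathsf ZK+i[\mathcal H,K]$, where $\mathsf Z$ differentiates the parameter $z$.

**Lemma 6.** *There is $P=P_0+\sum_{k=1}^{2n-1}\varepsilon^kP_k(z)$, with $P_k\in C_b^\infty(\Omega;\mathscr C)$, such that*
$$\mathscr DP=O(\varepsilon^{2n})\ \text{in }\mathscr B,\qquad\|P\boldsymbol\tau_a\|+\|P^\dagger\boldsymbol\tau_a\|\le C\varepsilon^{2n}.$$

*Proof.* We follow Nenciu's recursion. Suppose a partial sum $P$ satisfies
$$P^2-P=\varepsilon^kQ+O(\varepsilon^{k+1}),\qquad\mathscr DP=O(\varepsilon^k).$$
This holds for $P_0$ with $k=1$. The coefficient $Q\in\mathscr C$ commutes with $P_0$, because $P$ commutes with $P^2-P$. Adding $\varepsilon^k(1-2P_0)Q$ to $P$ therefore makes $P^2-P=O(\varepsilon^{k+1})$.

For this new $P$, write $\mathscr DP=\varepsilon^kY+O(\varepsilon^{k+1})$ with $Y\in\mathscr B$. Applying $\mathscr D$ to $P^2-P$ gives $P_0Y+YP_0=Y$. Take $K$ from Lemma 5(3) and add $i\varepsilon^kK$ to $P$. This cancels $Y$ and preserves $P^2-P=O(\varepsilon^{k+1})$. By induction, both $P^2-P$ and $\mathscr DP$ can be made $O(\varepsilon^{2n})$.

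Now let $u_a=P\boldsymbol\tau_a$, which has an expansion in every $H^1_l$. By (4.1), modulo $\varepsilon^{2n}$,
$$Pu_a=u_a,\qquad(\mathsf Z+i\mathcal H)u_a+\sum_bc_{ab}u_b=0.$$
Suppose all coefficients of the $u_a$ of order less than $k$ vanish, where $0\le k<2n$. Then the coefficients $(v^0,v',v'')$ of order $k$ lie in $H^1\cap\operatorname{ran}P_0$ and satisfy
$$\mathcal H_0v^0=0,\qquad\mathcal H_0v'=0,\qquad i\mathcal H_0v''=v'.$$
They vanish by Lemma 5(1). Hence $u_a=O(\varepsilon^{2n})$. The same argument applies to $P^\dagger$, since $\mathscr D(P^\dagger)=(\mathscr DP)^\dagger$ and $P_0^\dagger=P_0$. ∎

## 6. Proof of Theorem 1

Write $\phi=\Phi+\psi$, with $\Phi=GU$ and $\psi=Gw$, and put $\|w\|_X:=\|\psi\|_X$. Set
$$\beta=\sigma-s,\qquad g=f(U+w)-f(U),\qquad R=g-f'(U)w,\qquad e_1=\mathrm{Res}-i\beta\cdot\tau .$$
By (2.2),
$$(i\varepsilon\partial_t-H)\Phi=-G(f(U)+e_1),\qquad(i\varepsilon\partial_t-H)\psi=G(e_1-g),\tag{6.1}$$
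$$\varepsilon\dot w=-i\mathsf Lw-\beta\cdot(\tau+iSw)+iR-i\,\mathrm{Res}.\tag{6.2}$$
Note that $\varepsilon^{2n}\le\delta^2$ and $\delta\le\varepsilon$. From now on $\rho,\mathsf j$ are the densities of $w$.

### Step 0. Modulation and bootstrap

Starting from $(\gamma_0,z_0)$, determine the path by
$$\langle w(t),\nu_a\rangle=\langle w(0),\nu_a\rangle\qquad\text{for all }a.\tag{6.3}$$
At fixed $\phi$, the derivative of the left side along $Z_b$ is $-\langle\tau_b+iS_bw,\nu_a\rangle$. This is a fixed invertible diagonal matrix plus $O(\varepsilon+\|w\|)$. So the implicit function theorem gives a local $C^1$ path whenever $z\in\Omega$ and $\|w\|$ is small.

Take constants $M_1,M_2\ge2$ and $c\le1$. We work on the maximal interval $[0,T_*)$, with $T_*\le T$, on which the path exists and
$$z\in\Omega,\qquad\|w\|<M_1\delta,\qquad\|w\|_X<M_2\delta(1+t).\tag{6.4}$$
Constants $C_0$ are independent of $M_1,M_2$. Constants $C$ may depend on $M_1$, and constants $C'$ on both. We shall choose $M_1,M_2,c,\varepsilon_0$ in this order.

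Fix $\lambda>0$ with $(N-2)\lambda<4$. Since $1+T\le2\delta^{-\alpha/2}$ and $N\alpha<4$, the diamagnetic and Gagliardo–Nirenberg inequalities give, for small $\varepsilon_0$,
$$\int|w|^{2+\lambda}\le C'\delta^{2+\lambda(1-N\alpha/4)}\le\delta^2.\tag{6.5}$$
We use this for $\lambda=2p$. When $p>\frac12$, so that $N\le3$, we also use it for $\lambda=2p-1$ and $\lambda=4p-2$.

Let $\iota=1$ if $p>\frac12$ and $\iota=0$ otherwise, and let $\kappa=\min\{1,2p-\alpha\}>0$. Since $r/2\le|U|\le3r/2$,
$$|g-f(w)|\le C_0\big(r^{2p}|w|+\iota r|w|^{2p}\big),\tag{6.6}$$
$$|R|\le C_0\big(r^{2p-1}|w|^2+\iota|w|^{2p+1}\big),\tag{6.7}$$
$$|R-f(w)|\le C_0r^\kappa\big(|w|^{1+\alpha}+|w|^{1+2p}\big).\tag{6.8}$$
Indeed, (6.6) follows from $g-f(w)=\int_0^1(f'(U+\theta w)-f'(\theta w))w\,d\theta$. For $|w|\le r/4$, Taylor's formula gives $|R|\le C_0r^{2p-1}|w|^2$, which implies (6.7) and (6.8). For $|w|>r/4$, (6.7) follows from $|R|\le C_0|w|^{2p+1}$, and (6.8) follows from (6.6).

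By (6.5) and (6.7), for each fixed $l$,
$$\int|R|\,\langle y\rangle^lr\le C\delta^2.\tag{6.9}$$

### Step 1. The parameters

Pair (6.2) with $\nu_a$. Using (6.3) and (6.9), we obtain
$$\sum_b\beta_b\langle\tau_b+iS_bw,\nu_a\rangle=\langle w,L(i\nu_a)\rangle+O(\varepsilon\delta).$$
Thus $|\beta|\le C\delta$. For $\nu_a=i\partial_jr$ the first term on the right vanishes, and the off-diagonal matrix entries are $O(\varepsilon)$. Hence
$$|\beta|\le C\delta,\qquad|\beta''|\le C\varepsilon\delta.\tag{6.10}$$
With (2.4) and Lemma 4(2), this bounds the first two terms of (1.4). In particular $|\dot z|\le C$.

### Step 2. The energy norm grows at most linearly

Split $G^{-1}HG=h_1+h_2$, where
$$h_1=\tfrac12D^2+1+V(x)-V(q),\qquad h_2=\xi\cdot D+E_{cl}(z)-1.$$
Define
$$\mathcal F=\langle h_1w,w\rangle-\int\Psi,\qquad\Psi=\frac{|U+w|^{2p+2}-|U|^{2p+2}}{p+1}-2\operatorname{Re}\big(f(U)\bar w\big).$$
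Since $|\Psi|\le C_0(|w|^2+|w|^{2p+2})$, (6.5) gives $\|w\|_X^2\le C_0\mathcal F+C\delta^2$ and $\mathcal F(0)\le C\delta^2$.

We have $\langle h_1w,w\rangle=\langle H\psi,\psi\rangle-\xi\cdot\int\mathsf j-(E_{cl}-1)\int\rho$. So (6.1), (2.5) and (2.6) give
$$\varepsilon\frac d{dt}\langle h_1w,w\rangle=\varepsilon I+2\langle h_1w,i(g-e_1)\rangle,$$
where
$$I=\int(B(x)\xi-\dot\xi)\cdot\mathsf j+\int\big(\xi\cdot\nabla V(x)-\dot q\cdot\nabla V(q)\big)\rho .$$
Since $|\nabla V|^2\le CV$, we have $|I|\le C\delta\|w\|_X$.

The differential of $\Psi$ is $2\operatorname{Re}(\bar g\,dw+\bar R\,dU)$. Also $\Psi$ is unchanged when $U$ and $w$ are multiplied by a common phase. We may therefore differentiate $\int\Psi$ in the variables $(\Phi,\psi)$, using (6.1). The terms containing $h_2$ add up to $-\int\xi\cdot\nabla\Psi=0$, and we find
$$\varepsilon\frac d{dt}\int\Psi=-2\langle g,i(h_1w+e_1)\rangle-2\langle R,i(h_1U-f(U)-e_1)\rangle .$$
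Subtracting,
$$\varepsilon\dot{\mathcal F}=\varepsilon I-2\big\langle w,(h_1-f'(U))(ie_1)\big\rangle+2\big\langle R,i(h_1U-f(U))\big\rangle .$$
Here $ie_1=\beta\cdot\tau+i\,\mathrm{Res}$. By (2.1) and (6.10),
$$(h_1-f'(U))(ie_1)=-i\beta''\cdot\nabla r+O(\varepsilon\delta)=O(\varepsilon\delta)\quad\text{in }L^2.$$
By Lemma 4(1), $|h_1U-f(U)|\le C_0\varepsilon\langle y\rangle^lr$. With (6.9), we conclude that $|\dot{\mathcal F}|\le C\delta(\|w\|_X+\delta)$. Integration gives
$$\|w\|_X^2\le CM_2\delta^2(1+t)^2.\tag{6.11}$$

### Step 3. The local kinetic energy

Put $\mathcal D(t)=\int\langle y\rangle^{-3}|Dw|^2$ and $\mathcal M=\int\nabla\langle y\rangle\cdot\mathsf j$. Write the forcing in (6.1) as $e_1-g=-f(w)+e_2$. By (6.5), (6.6) and (6.10), $\|\langle y\rangle^2e_2\|\le C\delta$.

Test (2.6) with $\nabla\langle y\rangle$. The Hessian of $\langle y\rangle$ is at least $\langle y\rangle^{-3}$, so the stress term contributes at least $\mathcal D$. The remaining terms are bounded as follows:

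- those containing $\Delta\rho$ and $\rho^{p+1}$, by $C\delta^2$;
- those containing $\sigma'$ and the forces, by $C\varepsilon\delta\|w\|_X$;
- those containing $e_2$, by $C\delta\mathcal D^{1/2}+C\delta^2$.

Therefore $\frac12\mathcal D\le\varepsilon\dot{\mathcal M}+C\delta^2+C\varepsilon\delta\|w\|_X$. Since $|\mathcal M|\le C\delta\|w\|_X$,
$$\int_0^t\mathcal D\le C'\delta^2(\varepsilon+t+\varepsilon t^2).\tag{6.12}$$

### Step 4. The number of excitations is almost conserved

With $P=\Pi+K$ from Lemma 6, set
$$\mathcal N=\operatorname{Re}(P\mathbf w,\mathbf w)_J=\|w\|^2+\operatorname{Re}(K\mathbf w,\mathbf w)_J .$$
We differentiate the first term using (2.5) and the second using (6.2). The latter is legitimate because $K\in\mathscr C$ and $w\in C(H^1_{-l})\cap C^1(L^2_{-l})$ for some $l$. The contributions to $\varepsilon\dot{\mathcal N}$ other than that of $R$ are as follows.

- The linear flow and the motion of $z$ give $\operatorname{Re}((\mathscr DP+\beta\cdot ZP)\mathbf w,\mathbf w)_J=O(\delta^3)$.
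- The term $\beta\cdot\tau$ gives $O(\varepsilon^{2n}\delta^2)$, by Lemma 6.
- The term $i\beta\cdot Sw$ does not change $\|w\|^2$. It contributes $O(\delta^3)$ to the second term, since $K$ and $K^\dagger$ absorb one derivative and any polynomial weight.
- The residual gives $O(\varepsilon^{2n}\delta)=O(\delta^3)$.

For $R$, use $\langle if(w),w\rangle=0$ and (6.8). With $v=\langle y\rangle^{-2}|w|$, its contribution is at most
$$C\sum_{\lambda\in\{\alpha,2p\}}\int|w|^{1+\lambda}\big(r^\kappa|w|+|K\mathbf w|+|K^\dagger\mathbf w|\big)\le C\sum_{\lambda\in\{\alpha,2p\}}\Big(\int v^{2+\lambda}+\|w\|^{2+\lambda}\Big).$$
Here we used Young's inequality and the boundedness of $K,K^\dagger:L^2\to H^1_l$. Since $\lambda<4/N$, the Gagliardo–Nirenberg and diamagnetic inequalities give
$$\int v^{2+\lambda}\le C\|v\|^\lambda\|v\|_{H^1}^2\le C\delta^\lambda(\delta^2+\mathcal D).$$
Altogether $\varepsilon|\dot{\mathcal N}|\le C\delta^\alpha(\delta^2+\mathcal D)$. By (6.12) and the definition of $T$,
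$$|\mathcal N(t)-\mathcal N(0)|\le C'\delta^{2+\alpha}\big(1+t/\varepsilon+t^2\big)\le C'\delta^2(\delta^\alpha+c).\tag{6.13}$$

### Step 5. Closing the bootstrap

The mass $\|U\|^2+2\langle U,w\rangle+\|w\|^2$ is conserved, and $\|U\|^2=m+O(\delta^2)$. Hence $|\langle w,r\rangle|\le C_0\delta$ for small $\varepsilon_0$. By (6.3), also $|\langle w,\nu_a\rangle|\le C_0\delta$. Moreover $|\mathcal N(0)|\le C_0\delta^2$ and $P-P_0=O(\varepsilon)$. So Lemma 5(2) and (6.13) give
$$\|w\|^2\le C_0\delta^2+C'\delta^2(\delta^\alpha+c).\tag{6.14}$$

Choose $M_1$ with $M_1^2\ge8C_0$. Next choose $M_2\ge4C$, with $C$ as in (6.11). Finally choose $c$ and $\varepsilon_0$ so that $C'(\delta^\alpha+c)\le C_0$. Then (6.11) and (6.14) improve both norm bounds in (6.4) by a factor of $2$.

It remains to control $E_{cl}$. Since $r$ is real and even,
$$E(Gr)=\mathcal E(r)+\int\big(\tfrac12|\xi+\mathsf a|^2+V(x)\big)r^2=\mathcal E(r)+mE_{cl}(z)+O(\varepsilon^2).$$
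Since $\|HGr\|\le C_0$,
$$|E(\phi)-E(Gr)|\le C_0\big(\|\phi-Gr\|+\|\phi-Gr\|_X^2\big)\le C'(\varepsilon^2+\delta),$$
where we used $\delta^2(1+T)^2\le4\delta$. Conservation of $E$ now bounds the last term of (1.4). In particular $E_{cl}(z)\le E_*+\frac12$.

For fixed $\varepsilon$, the derivatives $\dot z$ and $\dot\gamma$ are bounded on $[0,T_*)$. So the path extends to $T_*$, and (6.4) still holds there. By Step 0 it can be continued further. Hence $T_*=T$, and (1.3)–(1.4) hold on $[0,T]$. ∎

### Proof of Corollary 2

(a) Fix an admissible $\alpha$ and take $\delta=\varepsilon^n$ with $n\alpha>2k$. For small $\varepsilon$ we have $T\ge\varepsilon^{-k}$ and $\delta(1+T)\le2\delta^{1/2}\le2\varepsilon^k$. Now use (1.3) and $U=r+O(\varepsilon^2)$.

(b) Both data satisfy the hypothesis of Theorem 1 with $n=2$ and $\delta=C\varepsilon^2$. For $\phi^S_{z_0}$ this follows from (3.1), because the term $\frac\varepsilon2(\nabla A(q_0)y)\cdot y$ of $\vartheta$ vanishes. Thus $T\ge c\varepsilon^{1-2\alpha}$. Take $\alpha=1$ if $p>\frac12$, and take $\alpha$ close to $2p$ otherwise. ∎
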